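# Illposedness via degenerate dispersion for the HVBK equations of superfluid helium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy problem for the three-dimensional incompressible Hall–Vinen–Bekarevich–Khalatnikov (HVBK) equations, which add two forces, vortex tension and mutual friction, to the Euler and Navier–Stokes equations. We prove that each force alone destroys local solvability, and that the two together restore it. With tension alone, which is the zero-temperature model, generic $C^\infty$ data near rigid rotation have no solution, even in $H^6$ and for arbitrarily short times. With friction alone, the same holds near every axial counterflow. With both forces, the system is locally wellposed in $C^\infty$ for all data with nowhere vanishing vorticity.

The zero-temperature result comes from degenerate dispersion. Following the method of Chae, Jeong and Oh, we compare hypothetical solutions with degenerating wave packets through a generalized energy identity. Our packets travel along moving vortex lines, require no symmetry of the background, and degenerate at a rate bounded below in terms of the entropy of the lines.

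## 1. Introduction

### 1.1. The HVBK equations

In a frame rotating with angular velocity $\Omega e_3$, $\Omega>0$, the incompressible HVBK equations on $\mathbb T^3$ read
$$
\begin{cases}
\partial_tv+v\cdot\nabla v+2\Omega e_3\times v+\nabla p_s=\nu\,\omega\cdot\nabla n-G,\\
\partial_tw+w\cdot\nabla w+2\Omega e_3\times w+\nabla p_n=\mu\Delta w+\varrho\,G,\\
\operatorname{div}v=\operatorname{div}w=0,
\end{cases}\tag{1.1}
$$
where
$$
\omega=\operatorname{curl}v+2\Omega e_3,\qquad n=\frac{\omega}{|\omega|},\qquad \kappa=n\cdot\nabla n,
$$
$$
G=\omega\times(\alpha\, n\times q+\alpha' q),\qquad q=w-v-\nu\, n\times\kappa .
$$
Here $v$ and $w$ are the velocities of the superfluid and the normal fluid, $\mu>0$ is the viscosity of the latter, and $\varrho>0$ is the ratio of their densities. The integral curves of $n$ are the *vortex lines*, and $\kappa$ is their curvature vector. The term with coefficient $\nu\ge0$ is the *vortex tension*. The force $G$, with coefficients $\alpha\ge0$ and $\alpha'\in\mathbb R$, is the *mutual friction*. It is often written with $\operatorname{curl}n$ in place of $n\times\kappa$, which gives the same $G$.

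The system goes back to Hall–Vinen [HV] and Bekarevich–Khalatnikov [BK], and is the standard macroscopic model of rotating helium II; see [BJ, Ho]. Jayanti and Trivisa [JT] proved global regularity in two dimensions, where the lines are straight and the tension vanishes. In three dimensions the tension is a quasilinear second order term with a degenerate symbol. To our knowledge, it has remained open whether smooth data have local solutions.

### 1.2. The case of a single force

Two reductions of (1.1) are in common use.

- **Zero temperature.** The normal fluid is absent, so that $\alpha=\alpha'=0$ and $w=0$. What remains is the conservative equation
$$
\partial_tv+v\cdot\nabla v+2\Omega e_3\times v+\nabla p_s=\nu\,\omega\cdot\nabla n,\qquad\operatorname{div}v=0.\tag{1.2}
$$
- **No tension.** Simulations of quantum turbulence often set $\nu=0$, sometimes with a further simplification of $G$; see for instance [RBL]. Flow of the normal fluid along the vortex lines is linearly destabilizing [GJO].

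### 1.3. Rough statement of the results

**Theorem 1.1.** *For smooth data with nowhere vanishing $\omega$, the Cauchy problem for (1.1) behaves as follows.*

| Tension | Friction | Conclusion |
|---|---|---|
| $\nu>0$ | $\alpha=\alpha'=0$ | generic data near $v=0$ have no solution |
| $\nu=0$ | $\alpha>0$ | generic data near $(v,w)=(0,We_3)$, $W\neq0$, have no solution |
| $\nu>0$ | $\alpha>0$ | all data have a unique local smooth solution |

When both forces vanish, (1.1) decouples into the Euler and Navier–Stokes equations.

### 1.4. Degenerate dispersive equations

**Hall-MHD and singular SQG equations.** Jeong and Oh [JO1] proved illposedness of the irresistive Hall-MHD system using wave packets whose frequency grows at an arbitrarily large rate. Chae, Jeong and Oh [CJO] developed the method for SQG equations with singular velocities; see [JO2] for one-dimensional equations. We take our scheme from these works. It consists of an $L^2$ energy identity for the linearized operator, an approximate solution with small $L^2$ error, and the use of the assumed regularity of a solution to treat the nonlinearity as a further $L^2$ error. Their backgrounds are symmetric, and the coefficient of the dispersion vanishes somewhere. In (1.2) the coefficient never vanishes, and the degeneration is caused by the geometry of the vortex lines.

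**Vortex filaments.** The tension moves each vortex line by the binormal flow; see Schwarz [Sc] and Kuznetsov–Ruban [KR]. Like Jerrard and Smets [JS] in their stability estimate for that flow, we compare two solutions through their unit tangents.

### 1.5. Main results

**Notion of solution.** All data are divergence-free. They are *admissible* if $\omega_0$ has no zeros. For $k\ge4$, an *$H^k$ solution of size at most $A$* on $[0,T]$ is a solution in $C([0,T];L^2)$ satisfying
$$
\|(n,v,w)\|_{L^\infty([0,T];H^k)}\le A,\qquad |\omega|\ge A^{-1}.
$$

**Assumption on the vortex lines.** For smooth admissible data, the flow $\Phi_\tau$ of $n_0$ preserves the measure $|\omega_0|\,dx$. We call $v_0$ *chaotic* if $\Phi_1$ has positive Kolmogorov–Sinai entropy for this measure, once normalized. A closed vortex line is *elliptic* if the derivative of its return map has trace in $(-2,2)$.

**Theorem A (Norm inflation at zero temperature).** *Let $\nu>0$ and let $v_0$ be chaotic. There are smooth data $v_0^{(\lambda)}$, converging to $v_0$ in $C^\infty$ as $\lambda\to\infty$, with the following property. For any $A,T>0$ and all sufficiently large $\lambda$, equation (1.2) has no $H^6$ solution of size at most $A$ on $[0,T]$ with datum $v_0^{(\lambda)}$.*

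**Theorem B (Nonexistence at zero temperature).** *Let $\nu>0$. Let $\mathcal U$ be either the ball $\{\|v_0\|_{H^6}<\epsilon_0\}$, with $\epsilon_0=\epsilon_0(\Omega)$ small, or the set of admissible $H^6$ data with an elliptic closed vortex line. The data for which (1.2) has an $H^6$ solution on some interval $[0,T]$, $T>0$, form a meagre subset of $\mathcal U\cap C^\infty$, and of $\mathcal U\cap H^k$ for every $k\ge6$.*

By Baire's theorem, smooth data without a solution are dense in $\mathcal U$.

**Theorem C (Nonexistence without tension).** *Let $\nu=0$ and $\alpha>0$. The conclusion of Theorem B holds for (1.1), with $\mathcal U$ the set of admissible $H^6$ data such that $n_0\cdot(w_0-v_0)$ has no zeros.*

**Theorem D (Wellposedness with both forces).** *Let $\nu,\alpha>0$ and let $k\ge4$ be an integer. Admissible data with $(n_0,v_0,w_0)\in H^k$ have an $H^k$ solution of (1.1) on $[0,T]$, where $T>0$ depends only on the coefficients and a bound for $\|(n_0,v_0,w_0)\|_{H^4}$. It is unique among $H^4$ solutions. Smooth data have smooth solutions, which depend continuously on the data in $C^\infty$.*

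### 1.6. Explicitly solvable toy model and discussion of difficulties

This subsection is only motivation. At high frequency, the perturbation $z$ of the tangent $n$ in (1.2) obeys
$$
\partial_tz=i\nu(n\cdot\nabla)^2z.
$$
The symbol $\nu(n\cdot\xi)^2$ vanishes on a plane, so its conservation along bicharacteristics does not bound $|\xi|$. If $n$ is replaced by $(x_1,-x_2,1)$, then
$$
z=a(e^{-x_3}x_1,\,e^{x_3}x_2)\,g(t,x_3),\qquad \partial_tg=i\nu\partial_{x_3}^2g,
$$
is an exact solution. When $g$ is a packet of frequency $\lambda$, it moves with speed $2\nu\lambda$, and the $x_2$-frequency of $z$ grows like $e^{2\nu\lambda t}$.

**Discussion of difficulties.** There are three obstacles to using this example.

1. The Biot–Savart law couples different lines and appears to lose a derivative. Lemma 2.1 shows that the coupling has order zero.
2. The background is a hypothetical solution of limited regularity, while the frequency must grow beyond every power of $\lambda$. Our error estimates therefore differentiate the packet only along the moving lines.
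3. On the torus, only an exponentially small part of a packet stays near one hyperbolic line, and that part is hidden by the $L^2$ error. We need stretching on a set of positive measure. We obtain it from positive entropy, whose density follows from the theorem of Berger and Turaev [BT].

### 1.7. Further open problems

We do not know whether Theorem B extends to all admissible data. We also do not treat zeros of $\omega$, solid walls, or the case $\alpha=0\ne\alpha'$.

### 1.8. Organization of the paper

Section 2 derives the energy structure, and Section 3 constructs the wave packets. Section 4 contains the results on entropy. Theorems A, B and C are proved in Section 5, and Theorem D in Section 6.

## 2. Preliminaries

We write $\|\cdot\|$ for the $L^2$ norm and $\mathbb P$ for the Leray projection, and set
$$
\partial_s=n\cdot\nabla,\qquad P=I-n\otimes n,\qquad Jf=n\times f,\qquad Mf=f\cdot\nabla n .
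$$
In Sections 2, 3 and 5, times lie in $[0,1]$. Implicit constants may depend on the coefficients, the size $A$ and the fixed background datum, but never on $\lambda$.

### 2.1. Motion of the vortex lines

Since $\omega\cdot\nabla n=-\omega\times J\kappa$, the first equation of (1.1) is
$$
\partial_tv+\mathbb P(\omega\times u)=0,\qquad u=U+\nu B\kappa,\tag{2.1}
$$
where
$$
U=v+(\alpha J+\alpha')(w-v),\qquad B=\alpha+(1-\alpha')J.
$$
Let $D_t=\partial_t+u\cdot\nabla$ and $\theta=n\cdot\partial_su$. Taking the curl of (2.1) gives the first of the following equations, and the second follows from it:
$$
D_t\omega=\omega\cdot\nabla u-\omega\operatorname{div}u,\qquad D_tn=P\partial_su.\tag{2.2}
$$
Hence the measure $d\sigma=|\omega|\,dx$ satisfies
$$
\int\partial_sf\,d\sigma=0,\qquad \frac{d}{dt}\int f\,d\sigma=\int(D_tf+\theta f)\,d\sigma.\tag{2.3}
$$
If $X(t,y)$ is the flow of $u$, then
$$
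(n_0\cdot\nabla_y)X=\ell\, n(t,X),\qquad \ell=\exp\int_0^t\theta(t',X(t',y))\,dt'.\tag{2.4}
$$
Indeed, by the second equation in (2.2), both sides solve $\dot f=f\cdot\nabla u$ with the same datum.

We call a vector field $f$ *normal* if $f\cdot n=0$. On normal fields we define $\nabla_s=P\partial_s$ and $\nabla_t=PD_t$. These derivatives are compatible with the scalar product and commute with $J$, and $J^2=-1$. We have
$$
\nabla_sf=\partial_sf+(\kappa\cdot f)n,\qquad \nabla_tf=D_tf+(D_tn\cdot f)n,
$$
and $[D_t,\partial_s]=-\theta\partial_s$ by (2.2). Therefore
$$
[\nabla_t,\nabla_s]=-\theta\nabla_s+rJ,\qquad r=n\cdot(\kappa\times D_tn).\tag{2.5}
$$

### 2.2. The difference of two solutions

Consider two $H^4$ solutions of size at most $A$, the second marked with a tilde. Operators without a tilde belong to the first. Put $\delta v=\tilde v-v$, define $\delta w$ and $\delta u$ likewise, and let
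$$
m=\tilde n-n,\qquad z=Pm,\qquad d=\|m\|+\|\delta v\|+\|\delta w\|.
$$
Since $\tilde\kappa-\kappa=\partial_sm+\tilde Mm$, subtraction gives
$$
D_tm=P\partial_s\delta u-\tilde M\delta u+O(|m|),\tag{2.6}
$$
$$
\begin{aligned}
\delta u={}&\nu B(\partial_sm+\tilde Mm)+m\times\big(\nu(1-\alpha')\tilde\kappa+\alpha(\tilde w-\tilde v)\big)\\
&+\delta v+(\alpha J+\alpha')(\delta w-\delta v).
\end{aligned}\tag{2.7}
$$
From $|\tilde n|=1$ we get $m=z-\frac12|m|^2n$. Thus $|z|\simeq|m|$ when $|m|\le1$, and in all cases
$$
\begin{gathered}
PD_tm=\nabla_tz+O(|m|),\qquad \partial_sm=\nabla_sz+O(|m|),\\
P\partial_s^2m=\nabla_s^2z+O(|m|).
\end{gathered}\tag{2.8}
$$

**Lemma 2.1.** *For all values of the coefficients,*
$$
\|\partial_s\delta v\|\lesssim\|m\|+\|\delta v\|,\tag{2.9}
$$
$$
\frac d{dt}\big(\|\delta v\|^2+\|\delta w\|^2\big)+\mu\|\nabla\delta w\|^2\lesssim d^2.\tag{2.10}
$$

*Proof.* We have $n\times\operatorname{curl}\delta v=n\times\tilde\omega=O(|m|)$. Expanding the left side gives
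$$
\partial_s\delta v=\nabla(n\cdot\delta v)+O(|m|+|\delta v|),
$$
which bounds $\mathbb P\partial_s\delta v$. Since $\operatorname{div}\delta v=0$, we also have
$$
\operatorname{div}(\partial_s\delta v)=\operatorname{div}(\delta v\cdot\nabla n-\delta v\operatorname{div}n),
$$
which bounds $(1-\mathbb P)\partial_s\delta v$. This proves (2.9).

Next, pair
$$
\partial_t\delta v+\mathbb P(\operatorname{curl}\delta v\times u+\tilde\omega\times\delta u)=0
$$
with $\delta v$. The first term in parentheses contributes $\int u\cdot(\frac12\nabla|\delta v|^2-\delta v\cdot\nabla\delta v)\,dx=O(d^2)$. In the second, the only derivative of a difference is $\partial_sm$, by (2.7). We move it onto $\delta v$ and use (2.9). Thus $\frac d{dt}\|\delta v\|^2\lesssim d^2$.

Finally, $\tilde G-G$ is a linear combination of $\operatorname{curl}\delta v$ and $\partial_sm$ with Lipschitz coefficients, plus terms bounded by $|m|+|\delta v|+|\delta w|$. Hence $\|\tilde G-G\|_{H^{-1}}\lesssim d$, and the Navier–Stokes energy estimate for $\delta w$ completes the proof of (2.10). ∎

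### 2.3. Generalized energy identity

Now let both solutions be $H^6$ solutions of (1.2). Then $n,v\in C_tC^4_x$, $u\in C_tC^3_x$ and $D_tn\in C_tC^2_x$. On normal fields, define
$$
\mathcal L=\nabla_t-\nu J\nabla_s^2-\nu\Sigma\nabla_s,\qquad\Sigma=JM-MJ.
$$
On the plane $n^\perp$, the matrix $\Sigma$ is a commutator with the rotation by $\pi/2$. It is therefore symmetric and satisfies $\Sigma J=-J\Sigma$. By (2.3), normal fields $f,g$ that are $C^1$ in $(t,x)$ and $C^2$ in $x$ obey
$$
\frac d{dt}\int f\cdot g\,d\sigma=\int\big(\mathcal Lf\cdot g+f\cdot\mathcal Lg+(\theta-\nu\nabla_s\Sigma)f\cdot g\big)\,d\sigma.\tag{2.11}
$$
In particular,
$$
\|f(t)\|\lesssim\|f(0)\|+\int_0^t\|\mathcal Lf\|\,dt'.\tag{2.12}
$$

**Proposition 2.2.** *As long as $|m|\le1$, we have $\|\mathcal Lz(t)\|\lesssim d(t)\lesssim d(0)$.*

*Proof.* Here (2.7) reads $\delta u=\nu J\partial_sm+\nu J\tilde Mm+\nu m\times\tilde\kappa+\delta v$. Inserting this in (2.6) gives
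$$
\begin{aligned}
D_tm={}&\nu J\partial_s^2m+\nu(J\tilde M-\tilde MJ)\partial_sm+\nu P\big((\kappa-\tilde\kappa)\times\partial_sm\big)\\
&+O(|m|+|\delta v|+|\partial_s\delta v|).
\end{aligned}
$$
Both $\tilde M-M$ and $\tilde\kappa-\kappa$ are $O(|m|+|\nabla m|)$. Applying $P$ and using (2.8), we obtain
$$
|\mathcal Lz|\lesssim|m|+|\nabla m|^2+|\delta v|+|\partial_s\delta v|.
$$
An integration by parts gives $\|\nabla m\|_{L^4}^2\lesssim\|m\|\,\|\nabla^2m\|_{L^\infty}\lesssim\|m\|$. With (2.9), this yields $\|\mathcal Lz\|\lesssim d$. The bound on $d$ then follows from (2.11) with $f=g=z$, (2.10) and Grönwall's inequality. ∎

## 3. Construction of degenerating wave packets

### 3.1. Initial data

Let $v_0$ be smooth and admissible. On every ball of sufficiently small radius $r_0=r_0(v_0)$, there are a smooth function $\psi$ with $n_0\cdot\nabla\psi=1$ and a smooth unit normal field $\mathbf e$. Fix a smooth $a\ge0$, not identically zero, supported in such a ball. For large $|\lambda|$, define
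$$
\phi_0=a\,e^{\lambda\psi J}\mathbf e,\qquad \epsilon=e^{-|\lambda|^{1/5}},\qquad\xi=-\lambda^{-1}J\phi_0,
$$
$$
v_0^{(\lambda)}=v_0+\epsilon\,\mathbb P(\xi\times\omega_0).\tag{3.1}
$$

**Lemma 3.1.** *We have $v_0^{(\lambda)}\to v_0$ in $C^\infty$. For the pair of data $(v_0,w_0)$ and $(v_0^{(\lambda)},w_0)$,*
$$
\|m(0)\|_{L^\infty}\lesssim\epsilon,\qquad\|\delta v(0)\|\lesssim\epsilon|\lambda|^{-1},
$$
$$
\|z(0)-\epsilon\phi_0\|_{C^j}\lesssim\epsilon|\lambda|^{j-1}\quad(j=0,1).
$$

*Proof.* The perturbation has $H^k$ norm $O_k(\epsilon|\lambda|^{k-1})$. Its curl is
$$
\delta\omega=\epsilon(\omega_0\cdot\nabla\xi-\xi\cdot\nabla\omega_0-\omega_0\operatorname{div}\xi)=O_{C^j}(\epsilon|\lambda|^j).
$$
The projection $P$ removes the last term, and $\nabla_s\xi=\phi_0+O_{C^j}(|\lambda|^{j-1})$. It remains to use $z(0)=P\delta\omega/|\omega_0+\delta\omega|$ and $\epsilon\le|\lambda|^{-1}$. ∎

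### 3.2. Error estimate and transport of the amplitude

Suppose that (1.2) has an $H^6$ solution with datum $v_0$, and let $\lambda>0$. Introduce
$$
\mathcal T=\nabla_t+2\nu\lambda\nabla_s-\nu\lambda^2J,\qquad\mathcal K=\nabla_s-\lambda J,
$$
so that
$$
\nabla_t-\nu J\nabla_s^2=\mathcal T-\nu J\mathcal K^2.\tag{3.2}
$$
Let $\phi$ solve $\mathcal T\phi=0$ with datum $\phi_0$. This is a linear ODE along the trajectories of $u+2\nu\lambda n$, with coefficients in $C_tC_x^2$. Hence $\phi$ is $C^1$ in $(t,x)$ and $C^2$ in $x$, and $|\phi|$ is constant on those trajectories. Our wave packet is
$$
\varphi=\phi-\frac1{2\lambda}\Sigma\phi .
$$

**Proposition 3.2.** *Let $1\le L\le\lambda$ and $0\le2\nu\lambda t\le L$. Then*
$$
\|\mathcal L\varphi(t)\|_{L^\infty}\lesssim L^2,\tag{3.3}
$$
$$
\big\|\,|\varphi(t,X(t,\cdot))|-a\circ\Phi_{-2\nu\lambda t}\big\|_{L^\infty}\lesssim L^2/\lambda.\tag{3.4}
$$

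*Proof.* By (2.5),
$$
[\mathcal T,\mathcal K]=-\theta\mathcal K+(r-\lambda\theta)J.
$$
The functions $\theta,r,\partial_s\theta,\partial_sr$ are bounded, so
$$
|\mathcal T\mathcal K\phi|\lesssim|\mathcal K\phi|+\lambda|\phi|,\qquad|\mathcal T\mathcal K^2\phi|\lesssim|\mathcal K^2\phi|+\lambda|\mathcal K\phi|+\lambda|\phi|.
$$
The commuted equations hold in distributions, and hence along the trajectories. Initially, $\mathcal K^j\phi_0=e^{\lambda\psi J}\nabla_s^j(a\mathbf e)=O(1)$. Integration gives $|\mathcal K^j\phi|\lesssim L^j$ for $j\le2$. Consequently,
$$
\nabla_s\phi=\lambda J\phi+O(L),\qquad\nabla_s^2\phi=-\lambda^2\phi+O(\lambda L),
$$
$$
\nabla_t\phi=-\nu\lambda^2J\phi+O(\lambda L).
$$
The tensors $\Sigma$, $\nabla_t\Sigma$, $\nabla_s\Sigma$ and $\nabla_s^2\Sigma$ are bounded. Using (3.2) and $\Sigma J=-J\Sigma$, we find
$$
\mathcal L\phi=\nu\lambda J\Sigma\phi+O(L^2),\qquad\mathcal L(\Sigma\phi)=2\nu\lambda^2J\Sigma\phi+O(\lambda L).
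$$
The leading terms cancel in $\mathcal L\varphi$, which proves (3.3).

By (2.4), the trajectories of $u+2\nu\lambda n$ are the curves $X(t,y(t))$ with $\dot y=2\nu\lambda\ell^{-1}n_0(y)$. Since $\ell=1+O(t)$, it follows that
$$
|\phi(t,X(t,y))|=a(\Phi_{-\tau}y),\qquad\tau=\tau(t,y)=2\nu\lambda t+O(\lambda t^2).
$$
The function $\tau\mapsto a(\Phi_{-\tau}y)$ has Lipschitz constant at most $\|\nabla a\|_{L^\infty}$, and $\varphi-\phi=O(\lambda^{-1})$. This proves (3.4). ∎

## 4. Chaotic vortex lines

### 4.1. Degeneration estimate

The next lemma shows that the amplitude in (3.4) degenerates exponentially. It is a variant of Kushnirenko's bound for the entropy of a smooth map [Ku]. We use the elementary properties of entropy in [Wa, Chapter 4].

**Lemma 4.1.** *Let $v_0$ be chaotic. There are an amplitude $a$ as in Section 3.1 and constants $c,C>0$ with the following property. If $g_0,\dots,g_{L-1}$ are $\Lambda$-Lipschitz functions on $\mathbb T^3$ and $\|g_j-a\circ\Phi_{-j}\|\le c$ for all $j$, then*
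$$
\log(1+\Lambda)\ge cL-C.
$$

*Proof.* Let $\sigma_0$ be the normalized measure $|\omega_0|\,dx$. Dyadic partitions generate the Borel sets, so every sufficiently fine one has positive entropy under $\Phi_1$. By subadditivity, there is a cube $E$ of diameter less than $r_0/2$ such that $\mathcal E=\{E,E^c\}$ has entropy $h_0=h(\Phi_1,\mathcal E)>0$.

Choose $\beta\in(0,\frac12)$ with
$$
-\beta\log\beta-(1-\beta)\log(1-\beta)\le h_0/2.
$$
Choose $a$ with $\|a-\mathbf 1_E\|_{L^1(\sigma_0)}\le\beta/6$. For small $c$, the hypothesis gives $\|g_j-a\circ\Phi_{-j}\|_{L^1(\sigma_0)}\le\beta/6$.

Let $\mathcal Q$ be a partition into $O((1+\Lambda)^3)$ cubes of diameter at most $\beta/(6(1+\Lambda))$. Let $\bar g_j$ be obtained by averaging $g_j$ on each cube. Since $\sigma_0$ is invariant,
$$
\|\bar g_j-\mathbf 1_{\Phi_jE}\|_{L^1(\sigma_0)}\le\beta/2.
$$
Thus $F_j=\{\bar g_j>\frac12\}\mathbin{\triangle}\Phi_jE$ has measure at most $\beta$. The partition $\Phi_j\mathcal E$ is coarser than $\mathcal Q\vee\{F_j,F_j^c\}$, so $H(\Phi_j\mathcal E\mid\mathcal Q)\le h_0/2$. Therefore
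$$
Lh_0\le H\Big(\bigvee_{j<L}\Phi_j\mathcal E\Big)\le\log\#\mathcal Q+\frac{Lh_0}2,
$$
which gives the claim. ∎

### 4.2. Density of chaotic data

We use the following case of [BT, Theorem A].

**Theorem 4.2 (Berger–Turaev).** *A smooth area-preserving diffeomorphism of the closed disc with an elliptic fixed point in its interior is a $C^\infty$ limit of smooth area-preserving diffeomorphisms of the disc with positive metric entropy.*

We also use Poincaré's generating function. Let $\nabla^\perp=(\partial_2,-\partial_1)$. For $S$ small in $C^2$, the relation
$$
h_S(y)-y=\nabla^\perp S\Big(\frac{y+h_S(y)}2\Big)
$$
defines an area-preserving map. Conversely, suppose that $h$ is $C^1$-close to the identity, and write $h(y)-y=Z(\bar y)$ with $\bar y=\frac12(y+h(y))$. Then
$$
Dh=(I+\tfrac12DZ)(I-\tfrac12DZ)^{-1},\tag{4.1}
$$
so $h$ preserves area exactly when $\operatorname{div}Z=0$. On a disc, this means $h=h_S$ for some $S$.

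**Proposition 4.3.** *Suppose that a smooth admissible $v_0$ has a closed vortex line whose linearized return map has trace in $[-2,2]$. Then $v_0$ is a $C^\infty$ limit of chaotic data.*

*Proof.* **Step 1: Realizing perturbations of the return map.** Choose a small flow box $D\times[0,\tau_0]$ that the line crosses once, along $y=0$. Choose coordinates $(y,\tau)$ in which the flux form of $\omega_0$ is $dy_1\wedge dy_2$. The return map $f$ to $\{\tau=0\}$ preserves area.

Let $S\in C_c^\infty(D)$ be small, and let $\chi(\tau)$ increase from $0$ to $1$ inside $(0,\tau_0)$. The isotopy $h_{\chi(\tau)S}$ is generated by a field $\nabla^\perp K(\tau,y)$, with $K$ compactly supported in the box. Adding $\mathbb P(K\nabla\tau)$ to $v_0$ changes the flux form to
$$
dy_1\wedge dy_2+dK\wedge d\tau,
$$
whose kernel is spanned by $\partial_\tau+\nabla^\perp K\cdot\partial_y$. The new return map is therefore $f\circ h_S$. The change of $v_0$ is small in $H^j$ if $S$ is small in $C^{j+1}$. We apply this construction three times.

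**Step 2: An invariant disc.** First take $S$ to be a small quadratic form times a cutoff, chosen so that the new $Df(0)$ is conjugate to an irrational rotation.

For any $j$, the Birkhoff normal form [Ar, Appendix 7] then gives area-preserving coordinates in which $f=f_j+O(|y|^{j})$, where $f_j$ is area-preserving and rotates each circle centered at $0$. Near $0$ we have $f^{-1}\circ f_j=h_S$ with $S=O(|y|^{j+1})$. Cutting $S$ off at scale $b$ gives a function of $C^j$ norm $O(b)$. After this second perturbation, $f=f_j$ on a small closed disc $D_0$, which is thus invariant. Both $j$ and $b$ are at our disposal.

**Step 3: Positive entropy.** Theorem 4.2 gives a map $g$ of $D_0$ with positive entropy, as close to $f$ as we wish. Write $f^{-1}\circ g=h_S$, and extend $S$ to a small compactly supported smooth function. After the third perturbation, the return map on $D_0$ is $g$. The lines through $D_0$ fill an invariant solid torus of positive measure, on which the flow is a suspension of $g$. By Abramov's formula [Ab], its entropy is that of $g$ divided by the mean return time, and so is positive. ∎

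**Lemma 4.4.** *Every smooth $v_0$ with $\|v_0\|_{H^6}<\epsilon_0$ satisfies the hypothesis of Proposition 4.3.*

*Proof.* We follow the classical argument in [Ar, Appendix 9]. Write $\omega=\omega_0$. For small $\epsilon_0$ we have $\omega_3>0$. The return map $f$ of $\{x_3=0\}$ is $C^1$-close to the identity and preserves $\omega_3\,dx_1dx_2$. Its mean displacement vanishes, because
$$
\int_{\mathbb T^2}(f(x)-x)\,\omega_3\,dx_1dx_2=\int_{\mathbb T^3}(\omega_1,\omega_2)\,dx=0.
$$
By Moser's construction [Mo], a change of coordinates $C^1$-close to the identity makes the area form constant. This leaves the mean displacement equal to zero.

In the new coordinates, write $f(y)-y=Z(\bar y)$ as above, so that $\operatorname{div}Z=0$. Since the forms $Z_i\,dZ_1\wedge dZ_2$ are exact,
$$
0=\int Z\,dy=\int Z\,\big(1+\tfrac14\det DZ\big)\,d\bar y=\int Z\,d\bar y.
$$
Hence $Z=\nabla^\perp S$ with $S$ periodic. A maximum point of $S$ is a fixed point of $f$. There $DZ$ is traceless with nonnegative determinant, so its eigenvalues are purely imaginary. By (4.1), the eigenvalues of $Df$ lie on the unit circle. ∎

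## 5. Proof of illposedness

Let $\mathcal S_{A,T}$ be the set of data having an $H^6$ solution of size at most $A$ on $[0,T]$. **This set is closed in $L^2$.** Indeed, for a sequence of such solutions, $\partial_t(v,w)$ is bounded in $H^4$. A subsequence converges in $C([0,T];H^5)$, which suffices to pass to the limit in the equations. The bounds persist by weak lower semicontinuity.

### 5.1. Norm inflation: proof of Theorem A

Take $a$ from Lemma 4.1 and define $v_0^{(\lambda)}$ by (3.1). Suppose that $v_0^{(\lambda)}\in\mathcal S_{A,T}$ along a sequence $\lambda\to\infty$. Then also $v_0\in\mathcal S_{A,T}$. We use its solution as the background, and the solution with datum $v_0^{(\lambda)}$ as the second solution in Section 2.

Set
$$
L=\lfloor\lambda^{1/4}\rfloor,\qquad t_j=\frac{j}{2\nu\lambda}\quad(0\le j\le L).
$$
For large $\lambda$ we have $t_L\le T$. Also $|m|\le1$ on $[0,t_L]$, since $\partial_tm$ is bounded. Apply (2.12) to $z-\epsilon\varphi$. By Lemma 3.1, Proposition 2.2 and (3.3),
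$$
\sup_{[0,t_L]}\|z-\epsilon\varphi\|\lesssim\frac\epsilon\lambda+t_L(\epsilon+\epsilon L^2)\lesssim\epsilon\lambda^{-1/4}.
$$
Define
$$
g_j(y)=\epsilon^{-1}|z(t_j,X(t_j,y))|.
$$
The maps $X(t_j,\cdot)$ are uniformly bi-Lipschitz. Hence (3.4) gives
$$
\|g_j-a\circ\Phi_{-j}\|\lesssim\lambda^{-1/4}\qquad(0\le j<L).
$$
On the other hand, $\nabla z$ is bounded in terms of $A$, so each $g_j$ has Lipschitz constant $O(\epsilon^{-1})$. Lemma 4.1 now yields
$$
c\lambda^{1/4}\le\log\epsilon^{-1}+C=\lambda^{1/5}+C,
$$
which fails for large $\lambda$. ∎

### 5.2. Nonexistence: proof of Theorem B

Both choices of $\mathcal U$ are open in $H^6$. By Proposition 4.3 and Lemma 4.4, chaotic data are dense in $\mathcal U\cap C^\infty$, and therefore in $\mathcal U\cap H^k$. By Theorem A, no chaotic datum is an interior point of $\mathcal S_{A,T}$ in any of these topologies. Thus each closed set $\mathcal S_{A,T}$ is nowhere dense in $\mathcal U$. The data having an $H^6$ solution form the countable union $\bigcup_{j\ge1}\mathcal S_{j,1/j}$. ∎

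### 5.3. Nonexistence without tension: proof of Theorem C

Here the same initial packets grow in amplitude. We detect this by the logarithmic convexity method of Agmon and Nirenberg [AN].

Fix smooth $(v_0,w_0)\in\mathcal U\cap\mathcal S_{A,T}$ and any amplitude $a$. Let $\varsigma$ be the sign of $n_0\cdot(v_0-w_0)$, and take $\lambda$ of sign $-\varsigma$. As in Section 5.2, it suffices to show that $(v_0^{(\lambda)},w_0)\notin\mathcal S_{A,T}$ for large $|\lambda|$. Suppose otherwise.

Since $\nu=0$, (2.6)–(2.9) give
$$
\nabla_tz=\mathcal Az+f,\qquad\|f\|\lesssim d+\|\nabla\delta w\|,
$$
where $\mathcal A=\gamma J\nabla_s$ and $\gamma=\alpha\, n\cdot(\tilde v-\tilde w)$. On an interval $[0,T_0]$ independent of $\lambda$, we have $|m|\le1$, $\varsigma\gamma\gtrsim1$ and $|D_t\gamma|\lesssim1$.

Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(|\gamma|^{-1}d\sigma)$, for which $\mathcal A$ is symmetric. Put
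$$
I=\langle z,z\rangle,\qquad Q=\langle\mathcal Az,z\rangle=\varsigma\int J\nabla_sz\cdot z\,d\sigma,
$$
$$
N=\frac QI,\qquad F^2=\frac{\langle f,f\rangle}I .
$$
By (2.3) and (2.5), where the terms containing $\theta$ cancel in $\dot Q$,
$$
\dot I=2\langle z,\mathcal Az+f\rangle+O(I),\qquad\dot Q=2\langle\mathcal Az,\mathcal Az+f\rangle+O(I).
$$
As $\langle(\mathcal A-N)z,z\rangle=0$, it follows that
$$
\dot N=\frac2I\big\langle(\mathcal A-N)z,(\mathcal A-N)z+f\big\rangle+O(1+|N|).
$$
Consequently,
$$
\frac d{dt}\log I\ge2N-C(1+F),\qquad\dot N\ge-F^2-C(1+|N|).\tag{5.1}
$$
Lemma 3.1 gives $I(0)\simeq\epsilon^2$ and $N(0)\gtrsim|\lambda|$. We work on the maximal initial subinterval of $[0,T_0]$ on which $I$ and $N$ are positive.

Let
$$
Y=\frac{\|\delta v\|^2+\|\delta w\|^2}I,\qquad R=\frac{\|\nabla\delta w\|^2}I .
$$
Then $F\lesssim1+\sqrt Y+\sqrt R$ and $Y(0)\le1$. By (2.10) and (5.1),
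$$
\dot Y+\mu R\le C(1+Y)+CY(1+F)\le\frac\mu2R+C(1+Y)^2.
$$
After reducing $T_0$, independently of $\lambda$, we obtain $Y+\int_0^tR\lesssim1$, and so $\int_0^tF^2\lesssim1$. For large $|\lambda|$, (5.1) now gives
$$
N(t)\ge c|\lambda|,\qquad I(t)\ge c\,\epsilon^2e^{c|\lambda|t}.
$$
The maximal subinterval is therefore all of $[0,T_0]$, and $I(T_0)\to\infty$ as $|\lambda|\to\infty$. This contradicts $|z|\le1$. ∎

## 6. Proof of wellposedness

We prove Theorem D, so $\nu,\alpha>0$. The friction produces diffusion along the vortex lines. It gains only the derivative $\partial_sn=\kappa$, but this is the only derivative that occurs in $u$.

**Step 1: A regularized system.** We treat $n$ as an unknown independent of $v$, and define $\partial_s,\kappa,P,J,B,U,u,G$ by the same formulas as before. For $0<\eta\le1$, consider the equation for $w$ together with
$$
\begin{aligned}
\partial_tn&=\nu B\partial_s\kappa+\nu\alpha|\kappa|^2n+P\partial_sU-u\cdot\nabla n+\eta(\Delta n+|\nabla n|^2n),\\
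\partial_tv&=-\mathbb P(\omega\times u)+\eta\Delta v.
\end{aligned}\tag{6.1}
$$
For $\eta=0$ and $|n|=1$, the first equation is $D_tn=P\partial_su$. We take smooth data converging to $(n_0,v_0,w_0)$ in $H^k$ as $\eta\to0$, with first component of unit length.

The second order part of this system is block diagonal, with symbols $\nu(n\cdot\xi)^2B+\eta|\xi|^2$, $\eta|\xi|^2$ and $\mu|\xi|^2$. Since $Bf\cdot f=\alpha|f|^2$, the system is strongly parabolic. The standard energy method [Ta, Chapter 15] gives a local smooth solution, which continues as long as its Sobolev norms stay bounded. The function $\zeta=|n|^2-1$ solves
$$
D_t\zeta=\nu\alpha\partial_s^2\zeta+\eta\Delta\zeta+2\big(\nu\alpha|\kappa|^2+\eta|\nabla n|^2-n\cdot\partial_sU\big)\zeta,
$$
so $|n|=1$ by the maximum principle.

**Step 2: Uniform estimates.** Set
$$
\mathcal N^2=\|n\|_{H^k}^2+\|v\|^2+\|\omega\|_{H^{k-1}}^2+\|w\|_{H^k}^2,\qquad\mathcal D=\mathcal N+\|\kappa\|_{H^k}.
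$$
In this step, constants depend only on $k$, the coefficients and $\|(n,v,w)\|_{C^2}$. We use the Moser product estimate and the commutator estimate
$$
\|[\partial^\beta,f]g\|\lesssim\|\nabla f\|_{L^\infty}\|g\|_{H^{k-1}}+\|f\|_{H^k}\|g\|_{L^\infty},\qquad|\beta|\le k.
$$
They give
$$
\|U\|_{H^k}+\|G\|_{H^{k-1}}\lesssim\mathcal N,\qquad\|u\|_{H^k}+\||\kappa|^2n\|_{H^k}\lesssim\mathcal D,
$$
$$
\|\partial_s\partial^\beta n-\partial^\beta\kappa\|\lesssim\mathcal N.\tag{6.2}
$$
Commute $\partial^\beta$ with $B\partial_s$ and $P\partial_s$, integrate $\partial_s$ by parts, and use (6.2). We obtain
$$
\int\partial^\beta(B\partial_s\kappa)\cdot\partial^\beta n\,dx=-\alpha\|\partial^\beta\kappa\|^2+O(\mathcal D\mathcal N),
$$
$$
\int\partial^\beta(P\partial_sU)\cdot\partial^\beta n\,dx=O(\mathcal D\mathcal N).
$$
The terms $u\cdot\nabla n$ and $|\kappa|^2n$ also contribute $O(\mathcal D\mathcal N)$. After summation in $\beta$, the terms with $\eta$ contribute at most
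$$
-\eta\|\nabla n\|_{H^k}^2+C\eta(\|\nabla n\|_{H^k}+\mathcal N)\mathcal N\le C\mathcal N^2.
$$

The vorticity satisfies
$$
D_t\omega=\omega\cdot\nabla u-\omega\operatorname{div}u+\eta\Delta\omega.
$$
Its $H^{k-1}$ estimate and the $L^2$ estimate for $v$ each contribute $O(\mathcal D\mathcal N)$. In the $H^k$ estimate for $w$, the force contributes $O(\mathcal N\|w\|_{H^{k+1}})$, which the viscosity absorbs up to $O(\mathcal N^2)$. Young's inequality now gives
$$
\frac d{dt}\mathcal N^2+\nu\alpha\|\kappa\|_{H^k}^2\le C_k\big(\|(n,v,w)\|_{C^2}\big)\,\mathcal N^2.\tag{6.3}
$$
Since $H^4\subset C^2$, the case $k=4$ gives a bound on an interval $[0,T]$ independent of $\eta$. On that interval (6.3) is linear for every larger $k$. Thus the regularized solutions exist on $[0,T]$ and are uniformly bounded in $H^k$.

**Step 3: The limit and the constraint.** The time derivatives are bounded in $H^{k-2}$. A subsequence therefore converges in $C([0,T];H^{k'})$ for every $k'<k$. The limit lies in $L^\infty([0,T];H^k)$ and solves the system with $\eta=0$.

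The limit satisfies both equations in (2.2). The first gives Cauchy's formula $\omega(t,X)=DX\,\omega_0/\det DX$, and the second gives (2.4). Together they yield
$$
\omega(t,X)=\frac{\ell\,|\omega_0|}{\det DX}\,n(t,X).
$$
Hence $|\omega|$ is bounded below and $n=\omega/|\omega|$. We have obtained an $H^k$ solution of (1.1).

**Step 4: Uniqueness and continuity.** Consider two $H^4$ solutions. By (2.7),
$$
\delta u=\nu B\partial_sm+O(|m|+|\delta v|+|\delta w|).
$$
Pair (2.6) with $m$, integrate by parts using (2.3), and use $\partial_sz=\partial_sm+O(|m|)$. This gives
$$
\frac12\frac d{dt}\int|m|^2\,d\sigma+\nu\alpha\int|\partial_sm|^2\,d\sigma\lesssim d\,\|\partial_sm\|+d^2.
$$
With (2.10), Young's inequality and Grönwall's inequality, we obtain $d(t)\le Ce^{Ct}d(0)$. This proves uniqueness.

For smooth data, Step 2 bounds every $H^k$ norm on the same interval, and the equations give smoothness in time. Interpolating these bounds with the estimate for $d$ gives continuous dependence in $C^\infty$. ∎
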